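\documentclass[oneside,reqno,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,url}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ord}{ord}
\newcommand{\X}{\mathbf{X}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

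\title[Subfields and the failure of quantum unique ergodicity]{Subfields and the failure of quantum unique ergodicity on $\PGL_2$ over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the analogue of the Rudnick--Sarnak quantum unique ergodicity conjecture for principal series eigenfunctions on compact quotients of $\PGL_2(k)$, for every non-archimedean local field $k$ that is a separable quadratic extension of another. This includes every local function field. The lattice may be taken to be a congruence lattice, and the entire mass concentrates on a closed null set. The limit measure has half the maximal entropy.

In characteristic zero we prove a converse: a quantum limit of that entropy with no Haar component must come from subfields of index two. Over $\Q_p$ the conjecture remains open, but we show that every quantum limit has full support, for every lattice. The proofs use Poincar\'e series of Nelson's microlocal lifts, the case of equality in the entropic uncertainty principle, and the measure classification of Ratner and Margulis--Tomanov.
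\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
Let $k$ be a non-archimedean local field, with ring of integers $\oo$, maximal ideal $\pp=\varpi\oo$, valuation $\ord$ and residue field of order $q$. Let $\Gamma$ be a discrete cocompact subgroup of $G:=\PGL_2(k)$. We study how the mass of an eigenfunction on $\X:=\Gamma\backslash G$ can be distributed when no Hecke symmetry is imposed.

Write $m_{\X}$ for the invariant probability measure on $\X$, and put $K:=\PGL_2(\oo)$. For torsion-free $\Gamma$, the quotient $\mathbf{Y}:=\X/K$ is a finite $(q+1)$-regular graph. The diagonal subgroup $A$ of $G$ plays the part of the geodesic flow. By an \emph{eigenfunction} we mean a locally constant function on $\X$ whose right translates span an irreducible representation of $G$.

The counterparts of Maass forms of large eigenvalue are the eigenfunctions generating a principal series representation $\pi_\chi:=\chi\boxplus\chi^{-1}$ of large \emph{level}. Here $\chi$ is a unitary character of $k^\times$, and the level $N$ is the conductor exponent of $\chi^2$. Nelson \cite{N} singled out vectors in $\pi_\chi$, the \emph{microlocal lifts}, whose $L^2$-mass is nearly $A$-invariant. We recall them in \S\ref{sec:lifts}.

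\begin{definition}[Quantum limits]
A \emph{quantum limit} on $\X$ is a weak limit of measures $|\varphi|^2\,m_{\X}$, where $\varphi$ runs through a sequence of $L^2$-normalized microlocal lifts on $\X$ whose levels tend to $\infty$.
\end{definition}

\begin{theorem}[Nelson \cite{N}]\label{thm:nelson}
Let $k=\Q_p$, and let $\Gamma$ arise from a maximal order in a definite quaternion algebra over $\Q$. Then $m_{\X}$ is the only quantum limit of microlocal lifts that are eigenfunctions of all the Hecke operators.
\end{theorem}

In \cite[\S1.6]{N} it is asked whether the Hecke hypothesis can be removed. It is observed there that the problem makes sense for an arbitrary lattice, and that it is the $p$-adic form of the conjecture of Rudnick--Sarnak \cite{RS}. The problem is posed for $\Q_p$. The local theory of \cite{N} applies to every $k$, so we consider it in that generality.

\begin{question}\label{q:que}
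Is $m_{\X}$ the only quantum limit on $\X$?
\end{question}

Two theorems on hyperbolic surfaces suggest what one might hope to prove without arithmetic input.

\begin{theorem}[Anantharaman--Nonnenmacher \cite{AN}, Dyatlov--Jin \cite{DJ}]\label{thm:real}
On a compact hyperbolic surface, every semiclassical measure of Laplace eigenfunctions has at least half the maximal entropy, and has full support.
\end{theorem}

It turns out that even the analogue of the second assertion depends upon the field.

\begin{theorem}[Main result]\label{thm:main}
Suppose that $k$ is a separable quadratic extension of a closed subfield. Then there is a cocompact congruence lattice $\Gamma\leq G$ for which some quantum limit is supported on a closed subset of $\X$ of measure zero. In particular, Question \ref{q:que} has a negative answer.
\end{theorem}

The hypothesis holds for every $k=\mathbb{F}_q((t))$, with subfield $\mathbb{F}_q((t^2+t^3))$. In characteristic zero, an example is given by $k=\Q_3(\sqrt5)$ and the unit group of the Hamilton quaternions with coefficients in $\Z[(1+\sqrt5)/2,\,1/3]$.

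\begin{remark}\label{rmk:graph}
The failure is visible on the graph $\mathbf{Y}$. Suppose that $q$ is odd. Then $\pi_\chi$ contains a \emph{balanced newvector}, which defines a function on non-backtracking paths $(x_{-N}\to\dotsb\to x_N)$ in $\mathbf{Y}$; see \cite[\S1.1--1.2]{N}. We show in \S\ref{sec:lattices} that for any $\eps>0$, one can choose $\Gamma$, a set $E\subset\mathbf{Y}$ of measure at most $\eps$, and nonzero balanced newvectors of unbounded level that vanish identically unless $x_0\in E$.
\end{remark}

\subsection{Main results; general form}\label{sec:general}
Let $k/k_0$ be a separable quadratic extension, and put $H:=\PGL_2(k_0)$. The group $A/(A\cap H)\cong k^\times/k_0^\times$ is compact.

\begin{definition}[Subfield measures]
Let $Z\subset\X$ be a compact orbit of $H$, and let $m_Z^0$ be its $H$-invariant probability measure. The associated \emph{subfield measure} $m_Z$ is the average of the translates of $m_Z^0$ by $A/(A\cap H)$.
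\end{definition}

The measure $m_Z$ is $A$-invariant. Its support $ZA$ is closed. It has measure zero, because $HA$ has dimension $4$ over $k_0$ while $G$ has dimension $6$.

\begin{theorem}[Subfield measures are quantum limits]\label{thm:scar}
Let $\Gamma\leq G$ be any cocompact lattice, and let $Z_1,\dotsc,Z_s$ be distinct compact $H$-orbits in $\X$. Let $\chi$ run through any sequence of characters of $k^\times/k_0^\times$ whose levels tend to $\infty$.
\begin{enumerate}
\item Eventually, $\pi_\chi$ occurs in $L^2(\X)$ with multiplicity at least $s$.
\item Every convex combination of $m_{Z_1},\dotsc,m_{Z_s}$ is the quantum limit of a sequence of microlocal lifts generating copies of these $\pi_\chi$.
\end{enumerate}
\end{theorem}

For an $A$-invariant probability measure $\mu$, let $h(\mu)$ denote the entropy of translation by $\mathrm{diag}(\varpi,1)$. Thus $h(m_{\X})=\log q$. Our second result says that subfield measures account for the extreme behavior.

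\begin{theorem}[Quantum limits of minimal entropy]\label{thm:entropy}
Let $k$ have characteristic zero, and let $\Gamma\leq G$ be any cocompact lattice. Every quantum limit $\mu$ satisfies $h(\mu)\geq\frac12\log q$. If equality holds, then
\begin{equation}\label{eq:classification}
\mu=\mu_{\mathrm{sub}}+t\,m_{\X}+t\,\mu_{\mathrm{zero}},
\end{equation}
where $0\leq t\leq 1/2$, where $\mu_{\mathrm{zero}}$ is an $A$-invariant probability measure of entropy zero, and where $\mu_{\mathrm{sub}}$ is a mixture, of total mass $1-2t$, of subfield measures attached to subfields of index two.

Consequently, $\X$ has a quantum limit that has entropy $\frac12\log q$ and is singular with respect to $m_{\X}$ if and only if $\X$ contains a compact orbit of $\PGL_2(k_0)$ for some closed subfield $k_0$ of index two.
\end{theorem}

The field $\Q_p$ has no proper closed subfield. There, the conclusion of Theorem \ref{thm:main} fails for every lattice, arithmetic or not.

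\begin{theorem}[Full support over $\Q_p$]\label{thm:support}
Let $k=\Q_p$, and let $\Gamma\leq G$ be any cocompact lattice. Then every quantum limit has support $\X$. Equivalently, for each nonempty open $O\subset\X$ there is $c>0$ such that $\int_O|\varphi|^2\geq c$ for all $L^2$-normalized microlocal lifts $\varphi$ of sufficiently large level.
\end{theorem}

\subsection{Method and earlier work}
The familiar counterexamples to quantum unique ergodicity for Anosov systems concern quantized maps of tori. Those of Faure--Nonnenmacher--De Bi\`evre \cite{FND} put half of the mass on a periodic orbit. Kelmer's \cite{Ke} put all of it on an invariant subtorus, and are the closest in spirit to Theorem \ref{thm:scar}.

Our eigenfunctions are Poincar\'e series. If $\chi$ is trivial on $k_0^\times$, then $\pi_\chi$ has an $H$-invariant functional, as is well known from the work of Flicker \cite{Fl} and Hakim \cite{Ha}. The resulting functions on $H\backslash G$ have compact support. This is an instance of the relative cuspidality studied by Kato--Takano \cite{KT}, and summing such functions over a lattice is a standard way to make automorphic forms (compare \cite{PSP}). What we need is a precise support statement for the microlocal lift (Lemma \ref{lem:support}): its support shrinks to $HA$ as $N\to\infty$.

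Theorems \ref{thm:entropy} and \ref{thm:support} follow the strategies of \cite{AN} and \cite{DJ}, in which an uncertainty principle relates the stable and unstable directions. Over $k$ this relation is an exact finite Fourier transform. Its size may be held fixed while $N\to\infty$ (Proposition \ref{prop:model}). Equality in the entropy bound therefore forces \emph{exact} equality in an uncertainty principle on a finite group, and this produces unipotent invariance.

For Theorem \ref{thm:support} we use an uncertainty principle on $\Z/p^r\Z$ of the kind proved by Osgood--Siripuram--Wu \cite{OSW}. Their result underlies the fractal uncertainty principle over $\Q_p$ of Badalucco--Franchi \cite{BF}, obtained independently by R.~Shi. We need only a finite statement, and include its short proof.

\subsection{Further remarks}

\begin{remark}
We do not settle Question \ref{q:que} for $k=\Q_p$, the case in which it was first asked. Nor do we know whether $t>0$ can occur in \eqref{eq:classification}; that would be the analogue of the examples in \cite{FND}.
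\end{remark}

\begin{remark}
Theorem \ref{thm:nelson} is expected to extend to Hecke eigenforms over totally real fields and function fields \cite[\S1.6]{N}. Theorem \ref{thm:main} is consistent with this, and shows that the Hecke hypothesis cannot be dropped from such an extension.
\end{remark}

\begin{remark}
Theorem \ref{thm:scar} applies also to non-arithmetic lattices. A torsion-free cocompact lattice is a free group. By M.~Hall's theorem, we may pass to a subgroup of finite index in which the intersection with $H$ is a free factor. Perturbing the remaining generators slightly gives uncountably many conjugacy classes of cocompact lattices, each having a compact $H$-orbit.
\end{remark}

\subsection*{Organization of this paper}
In \S\ref{sec:prelim} we set up the principal series and derive the finite model of a quantum limit. Theorems \ref{thm:scar} and \ref{thm:main} are proved in \S\ref{sec:scars}, Theorem \ref{thm:entropy} in \S\ref{sec:entropy}, and Theorem \ref{thm:support} in \S\ref{sec:full}.

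\section{Representation-theoretic preliminaries}\label{sec:prelim}

\subsection{Notation}
We write elements of $G$ as matrices, and put
\[
n(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
n'(y):=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad
a(u):=\begin{pmatrix}u&0\\0&1\end{pmatrix}.
\]
Thus $a(u)^{-1}n(x)a(u)=n(x/u)$ and $a(u)^{-1}n'(y)a(u)=n'(uy)$. For $c\geq1$, the principal congruence subgroup is $K(c)=n(\pp^c)\,a(1+\pp^c)\,n'(\pp^c)$. We denote by $G^+$ and $H^+$ the images of $\SL_2(k)$ and $\SL_2(k_0)$.

The representation $\pi_\chi$ consists of the smooth functions $v$ on $G$ satisfying $v(n(x)a(u)g)=|u|^{1/2}\chi(u)v(g)$. We identify $v$ with the function $f(t):=v(n'(t))$ on $k$. Then $\|v\|^2=\int_k|f|^2$, and
\begin{equation}\label{eq:action}
\begin{split}
(n'(y)f)(t)&=f(t+y),\qquad (a(u)f)(t)=|u|^{1/2}\chi(u)f(ut),\\
(n(x)f)(t)&=|1+tx|^{-1}\chi^{-2}(1+tx)\,f\big(t/(1+tx)\big).
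\end{split}
\end{equation}
We always assume that $N\geq2$. In particular, $\pi_\chi$ is irreducible.

\subsection{Microlocal lifts}\label{sec:lifts}
For $m\in\Z$, let $v_m\in\pi_\chi$ be the unit vector $q^{(N-m)/2}1_{\pp^{N-m}}$. Let $J_m$ be the compact open subgroup $n(\pp^m)\,a(\oo^\times)\,n'(\pp^{N-m})$. It follows from \eqref{eq:action} that
\begin{equation}\label{eq:eigen}
a(u)v_m=\chi(u)v_{m+\ord u},\qquad
jv_m=\chi(\det j/\delta^2)\,v_m\quad\text{for }j=\begin{pmatrix}*&*\\ *&\delta\end{pmatrix}\in J_m.
\end{equation}
Given an equivariant isometry $\pi_\chi\to L^2(\X)$, let $\varphi_m$ denote the image of $v_m$, and put $\mu_m:=|\varphi_m|^2m_{\X}$. The $L^2$-normalized \emph{microlocal lifts} on $\X$ are the functions $\varphi_{\lfloor N/2\rfloor}$ obtained in this way; see \cite[\S1.3, \S6.2]{N}.

\begin{lemma}\label{lem:fourier}
Let $1\leq r\leq N/2$. Then $\psi(s):=\chi^2(1+\varpi^{N-r}s)$ is an additive character of $\oo/\pp^r$ that is primitive, meaning nontrivial on $\pp^{r-1}$. For $m\in\Z$ and $x\in\oo$,
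\[
n(\varpi^mx)\,v_{m+r}=q^{-r/2}\sum_{y\in\oo/\pp^r}\psi(xy)\,n'(\varpi^{N-m-r}y)\,v_m.
\]
\end{lemma}
\begin{proof}
The first assertion holds because $2(N-r)\geq N$. By \eqref{eq:action}, both sides of the identity are supported on $\pp^{N-m-r}$. At $t=-\varpi^{N-m-r}y$, both take the value $q^{(N-m-r)/2}\psi(xy)$.
\end{proof}

The last assertion of the following lemma is Nelson's diagonal invariance. We prove it directly, since we need it for all $k$ and $\Gamma$.

\begin{lemma}\label{lem:invariance}
Let $\mu=\lim\mu_{\lfloor N/2\rfloor}$ be a quantum limit. Fix $r\geq1$ and a locally constant function $\Psi$ on $\X$.
\begin{enumerate}
\item If $\Psi$ is $n(\pp^r)$-invariant, then $\mu_r(\Psi)\to\mu(\Psi)$.
\item If $\Psi$ is $n'(\pp^r)$-invariant, then $\mu_{N-r}(\Psi)\to\mu(\Psi)$.
\end{enumerate}
Moreover, $\mu$ is $A$-invariant.
\end{lemma}
\begin{proof}
Lemma \ref{lem:fourier} with $r=1$ and Plancherel's formula give, for $z\in\X$,
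\[
\sum_{x\in\oo/\pp}|\varphi_{m+1}(z\,n(\varpi^mx))|^2=\sum_{y\in\oo/\pp}|\varphi_m(z\,n'(\varpi^{N-m-1}y))|^2.
\]
Integrating against $\Psi$, we obtain $\mu_{m+1}(\Psi)=\mu_m(\Psi)$ whenever $\Psi$ is invariant under $n(\pp^m)$ and $n'(\pp^{N-m-1})$. For large $N$, this applies to all $r\leq m\leq\lfloor N/2\rfloor$ in case (1), and to all $\lfloor N/2\rfloor\leq m<N-r$ in case (2).

It also applies to $m=\lfloor N/2\rfloor$ for any fixed $\Psi$. By \eqref{eq:eigen}, the measure $\mu_m$ is $a(\oo^\times)$-invariant, and $\mu_{m+1}$ is its translate by $a(\varpi)^{-1}$. Hence $\mu$ is $A$-invariant.
\end{proof}

\subsection{A finite model}
Given a primitive character $\psi$ of $\oo/\pp^r$, define the unitary Fourier transform $\hat F(y):=q^{-r/2}\sum_xF(x)\psi(-xy)$ on $\ell^2(\oo/\pp^r)$.

\begin{proposition}\label{prop:model}
Let $\mu$ be a quantum limit, and let $r\geq1$. There are a primitive character $\psi$ of $\oo/\pp^r$ and a probability measure $\lambda$ on the space of triples
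\[
(z,z',F),\qquad z,z'\in\X,\quad F\in\ell^2(\oo/\pp^r),\quad\|F\|=1,
\]
with the following property. If $\Psi$ and $\Psi'$ are bounded Borel functions on $\X$, invariant under $n(\pp^r)$ and $n'(\pp^r)$ respectively, then
\begin{align}
\mu(\Psi)&=\int\sum_{x}|F(x)|^2\,\Psi(z\,n(x))\,d\lambda,\label{eq:model1}\\
\mu(\Psi')&=\int\sum_{y}|\hat F(y)|^2\,\Psi'(z'n'(y))\,d\lambda.\label{eq:model2}
\end{align}
\end{proposition}
\begin{proof}
Pass to a subsequence along which the character $\psi$ of Lemma \ref{lem:fourier} is constant. For $z\in\X$, put $F_z(x):=\varphi_r(z\,n(x))$ and $z':=z\,a(\varpi^{r-N})$. By Lemma \ref{lem:fourier} with $m=0$ and \eqref{eq:eigen},
\[
|\hat F_z(y)|=|\varphi_0(z\,n'(\varpi^{N-r}y))|=|\varphi_{N-r}(z'n'(y))|.
\]
Let $\lambda_N$ be the law of $(z,z',F_z/\|F_z\|)$ under the probability measure $q^{-r}\|F_z\|^2\,dm_{\X}(z)$. With $\lambda_N$ in place of $\lambda$, the right sides of \eqref{eq:model1} and \eqref{eq:model2} equal $\mu_r(\Psi)$ and $\mu_{N-r}(\Psi')$.

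The space of triples is compact; let $\lambda$ be a limit point of the $\lambda_N$. Lemma \ref{lem:invariance} gives both identities for locally constant test functions. Such functions determine measures on $\X/n(\pp^r)$ and $\X/n'(\pp^r)$, so the identities hold in general.
\end{proof}

\section{Construction of scars}\label{sec:scars}
In this section, $k/k_0$ is a separable quadratic extension with conjugation $x\mapsto\bar x$, and $\chi$ is trivial on $k_0^\times$.

Such characters exist with arbitrarily large level. Indeed, $k^\times/k_0^\times$ is an infinite compact group that embeds in $k^\times$ via $x\mapsto x/\bar x$. Its $2$-torsion is thus finite, so there are infinitely many characters of the form $\chi^2$. Only finitely many of them have a given conductor.

\subsection{The invariant functional}
On $k_0$ we have $|\cdot|_k=|\cdot|_{k_0}^2$. Each $f\in\pi_\chi$ is $O(|t|_k^{-1})$ at infinity, so the integral
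\[
\ell(f):=\int_{t\in k_0}f(t)\,dt
\]
converges. For $x,y,u\in k_0$, the factors in \eqref{eq:action} are precisely the Jacobians on $k_0$ of the corresponding substitutions. Therefore $\ell$ is $H$-invariant. Note that $\ell(v_m)>0$.

\begin{lemma}[Support of the microlocal lift]\label{lem:support}
Let $m\in\Z$ and $g\in G$. If $\ell(gv_m)\neq0$, then $g\in HAJ_m$.
\end{lemma}
\begin{proof}
There is $t\in k_0$ with $v_m(n'(t)g)\neq0$. Hence $n'(t)g=n(x)a(u)n'(y)$ for some $x\in k$, $u\in k^\times$ and $y\in\pp^{N-m}$. With $m':=m+\ord u$, we then have
\begin{equation}\label{eq:nonzero}
\ell(n(x)v_{m'})\neq0.
\end{equation}
It suffices to show that $x\in k_0+\pp^{m'}$, for then $n(x)a(u)\in Ha(u)n(\pp^m)$.

Suppose otherwise. Translating $x$ by an element of $k_0$ preserves \eqref{eq:nonzero}, so we may assume that $|x|$ is minimal in $x+k_0$. Then $\ord x<m'$, and $|s+xs'|=\max(|s|,|xs'|)$ for all $s,s'\in k_0$.

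Choose $w\in\pp^{N-1}$ with $\chi^2(1+w)\neq1$, and write $w=s+xs'$ with $s,s'\in k_0$. Both $s$ and $xs'$ lie in $\pp^{N-1}$. Put $b:=s'/(1+s)\in k_0$, so that $1+w=(1+s)(1+xb)$. Then
\[
\chi^2(1+xb)\neq1,\qquad \ord b\geq N-1-\ord x\geq N-m'.
\]
The matrix
\[
j:=\begin{pmatrix}1+\bar xb&0\\ b&1+xb\end{pmatrix}
\]
therefore belongs to $J_{m'}$. Since $\chi$ is trivial on norms, \eqref{eq:eigen} gives $jv_{m'}=\chi^{-2}(1+xb)v_{m'}$. On the other hand,
\[
n(x)\,j\,n(-x)=1+b\begin{pmatrix}x+\bar x&-x\bar x\\1&0\end{pmatrix}\in H.
\]
Thus $\ell(n(x)v_{m'})=\ell(n(x)jv_{m'})=\chi^{-2}(1+xb)\,\ell(n(x)v_{m'})$, contrary to \eqref{eq:nonzero}.
\end{proof}

The set $HAJ_m$ is compact modulo $H$, and $v_m$ generates $\pi_\chi$. It follows that $g\mapsto\ell(gv)$ has compact support modulo $H$ for every $v\in\pi_\chi$.

\subsection{Proof of Theorem \ref{thm:scar}}
Write $Z_i=\Gamma g_iH$ and $\Gamma_i:=\Gamma\cap g_iHg_i^{-1}$. Since $Z_i$ is compact, the set $Hg_i^{-1}\Gamma$ meets each compact subset of $H\backslash G$ in finitely many points. For $v\in\pi_\chi$, the sum
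\begin{equation}\label{eq:poincare}
P_iv(g):=\sum_{\gamma\in\Gamma_i\backslash\Gamma}\ell(g_i^{-1}\gamma g\,v)
\end{equation}
is therefore locally finite. It defines an equivariant map $P_i$ from $\pi_\chi$ to the locally constant functions on $\X$.

Take $m=\lfloor N/2\rfloor$, and put $\Phi(g):=\ell(gv_m)$. Rescale $\ell$ so that $\int_{H\backslash G}|\Phi|^2=1$. By Lemma \ref{lem:support}, for each fixed $c$ we eventually have
\begin{equation}\label{eq:shrink}
\supp\Phi\subset HAK(c).
\end{equation}
It suffices to prove the theorem along a subsequence of any given subsequence. We may thus assume that $|\Phi|^2\,dg$ converges to a Radon measure $\kappa$ on $G$. This measure is left $H$-invariant and supported on $HA$. So it is an average of right translates of Haar measure on $H$, with respect to some probability measure $\kappa_0$ on $A/(A\cap H)$.

\emph{Cross terms.} We claim that for any compact open $D\subset G$ and any $b\in G\setminus H$,
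\begin{equation}\label{eq:cross}
\int_D|\Phi(g)\Phi(bg)|\,dg\to0.
\end{equation}
By Cauchy--Schwarz and \eqref{eq:shrink}, the upper limit is $O\big(\kappa(D\cap b^{-1}HAK(c))^{1/2}\big)$, uniformly in $c$. Letting $c\to\infty$, we reduce to showing that $\kappa(b^{-1}HA)=0$.

Let $h\in H$ and $a\in A$. If $bha\in HA$, then $b$ maps $h\infty\in\mathbb{P}^1(k_0)$ into $\mathbb{P}^1(k_0)$. An element of $G$ is determined by its effect on three points, and $H$ is triply transitive on $\mathbb{P}^1(k_0)$. As $b\notin H$, there are at most two possibilities for $h\infty$. Such $h$ form a null set in $H$, which proves \eqref{eq:cross}.

\emph{Diagonal terms.} On a fixed compact open set that surjects onto $\X$, the sums $P_iv_m$ involve only the functions $\Phi(b\,\cdot)$ for a fixed finite collection of cosets $Hb$. The cosets belonging to different pairs $(i,\Gamma_i\gamma)$ are distinct. By \eqref{eq:cross}, products of distinct terms tend to zero in $L^1$. Unfolding the remaining terms, we find for each continuous $\Psi$ on $\X$ that
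\[
\int_{\X}\Psi\,P_iv_m\,\overline{P_{i'}v_m}\;\longrightarrow\;1_{i=i'}\,c_i\iint\Psi(za)\,dm^0_{Z_i}(z)\,d\kappa_0(a).
\]
Here $c_i>0$ is proportional to the volume of $Z_i$, and does not depend upon the subsequence.

Taking $\Psi=1$ shows that $P_1,\dotsc,P_s$ are eventually linearly independent. This is assertion (1).

Let $t_i\geq0$ have sum $1$. The microlocal lift $\varphi:=\sum_i(t_i/c_i)^{1/2}P_iv_m$ has norm tending to $1$. Its mass converges to the $\kappa_0$-average of the translates of $\sum_it_im_{Z_i}^0$. This limit is $A$-invariant by Lemma \ref{lem:invariance}, so it equals its own average over $A/(A\cap H)$. That average is $\sum_it_im_{Z_i}$, which proves (2).\qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:lattices}
By weak approximation and Krasner's lemma, we may choose a global field $F_0$ having a place $w$ with completion $k_0$, and a separable quadratic extension $F/F_0$ with $F\otimes_{F_0}k_0=k$. In characteristic zero we may take both fields totally real.

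Choose a quaternion algebra $B_0$ over $F_0$ that splits at $w$, and ramifies at all archimedean places and at some finite place split in $F$. Then $B:=B_0\otimes F$ is a division algebra. Let $R_0\subset B_0$ be an order over the ring of $\{w\}$-integers of $F_0$, and let $R\subset B$ be its extension to the $\{w\}$-integers of $F$. Fix a splitting of $B_0$ at $w$.

By the standard compactness theorem for unit groups of division algebras (see \cite{V}), the images of $R^\times$ in $G$ and of $R_0^\times$ in $H$ are cocompact lattices. Let $\Gamma$ be the first of these. The orbit $Z=\Gamma\backslash\Gamma H$ is compact, so Theorem \ref{thm:scar} shows that $m_Z$ is a quantum limit.\qed

\medskip
We now justify Remark \ref{rmk:graph}. For odd $q$, the character $\chi$ has conductor exponent $N$. By \eqref{eq:action}, the vector $\chi^{-1}1_{\oo^\times}$ is fixed by $n(\pp^N)$, $a(\oo^\times)$ and $n'(\pp^N)$, so it is the balanced newvector. It is a linear combination of the vectors $n'(y)v_0$ with $y\in\oo$, and $J_0\subset K$. By Lemma \ref{lem:support}, its image under \eqref{eq:poincare} is supported on $ZAK$. That image is nonzero for large $N$, because a nonzero equivariant map on $\pi_\chi$ is injective.

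It remains to make $ZAK$ small. Put $\Gamma_0:=\Gamma\cap H$. For a nonzero ideal $\mathfrak a$ of the $\{w\}$-integers of $F_0$, let $\Gamma(\mathfrak a)$ be the image of $R^\times\cap(1+\mathfrak aR)$. These subgroups are normal in $\Gamma$, stable under $\gamma\mapsto\bar\gamma$, and have trivial intersection. If $\gamma$ lies in every $\Gamma_0\Gamma(\mathfrak a)$, then $\gamma^{-1}\bar\gamma$ lies in every $\Gamma(\mathfrak a)$, so $\gamma\in\Gamma_0$. Since $\Gamma_0$ has infinite index in $\Gamma$, the congruence lattices $\Gamma_0\Gamma(\mathfrak a)$ have unbounded covolume. The volume of $\Gamma_0\backslash HAK$ is finite and independent of $\mathfrak a$, so replacing $\Gamma$ by a suitable $\Gamma_0\Gamma(\mathfrak a)$ gives $m_{\X}(ZAK)\leq\eps$.

\section{Minimal entropy}\label{sec:entropy}
In this section, $k$ is an extension of $\Q_p$ of degree $d$. We prove Theorem \ref{thm:entropy}.

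\subsection{Results to be used}
The group $n(k)$ acts freely on $\X$. Indeed, if $n(x)$ fixes $z$, then $n(\varpi^jx)$ fixes $za(\varpi^{-j})$ for all $j$, and compactness forces $x=0$.

For a probability measure $\mu$ on $\X$, let $\mu_z$ denote its conditional measure on the orbit $z\,n(\oo)$. We regard it as a measure on $\oo$ via $x\mapsto z\,n(x)$, and write $\mu_z^{(r)}$ for its image in $\oo/\pp^r$. Let $\Ent$ denote Shannon entropy. We use three known facts.

\begin{itemize}
\item[(E)] If $\mu$ is invariant under $a(u)$, where $r=\ord u\geq1$, then the entropy of $a(u)$ is $\int\Ent(\mu_z^{(r)})\,d\mu(z)$. The $a(u)$-ergodic components of $\mu$ have, almost everywhere, the same conditional measures as $\mu$. Both statements hold also with $n'$ in place of $n$. See \cite[\S9]{MT} and \cite[\S7]{EL}.
\item[(U)] Each unit vector $F\in\ell^2(\oo/\pp^r)$ satisfies Hirschman's inequality
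\[
\Ent(|F|^2)+\Ent(|\hat F|^2)\geq r\log q.
\]
If equality holds, then $|F|^2$ is uniform on a coset of a subgroup, and $|\hat F|^2$ is uniform on a coset of its annihilator. See \"Ozayd\i n--Przebinda \cite{OP}.
\item[(R)] Let $k_0$ be a closed subfield of $k$. Every ergodic $H^+$-invariant probability measure on $\X$ is the $L$-invariant measure on a closed orbit of some closed subgroup $L\supset H^+$. See Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}.
\end{itemize}

\subsection{The inequality}
Let $\mu$ be a quantum limit. Fix $r\geq1$, and take $\lambda$ as in Proposition \ref{prop:model}. Choose a Borel section for the orbits of $n(\oo)$, and write $z=\sigma(z)n(\xi(z))$ accordingly.

Sample $(z,z',F)$ from $\lambda$, and then sample $x$ from $|F|^2$. By \eqref{eq:model1}, the pair $(\sigma(z),\,\xi(z)+x\bmod\pp^r)$ has the same law as $(\sigma,\,\xi\bmod\pp^r)$ has under $\mu$. Conditioning does not increase entropy, so (E) gives
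\[
r\,h(\mu)=\Ent\big(\xi(z)+x\bmod\pp^r\mid\sigma(z)\big)\geq\Ent\big(x\mid z,z',F\big)=\int\Ent(|F|^2)\,d\lambda.
\]
Equality holds only if $|F|^2=\mu_z^{(r)}$ for $\lambda$-almost every triple. The same argument applies to $n'$ and $\hat F$. Adding the two inequalities and using (U), we obtain $h(\mu)\geq\frac12\log q$.

\subsection{Unipotent invariance}
Assume from now on that $h(\mu)=\frac12\log q$. All the inequalities above are then equalities, for every $r$. By (U), the measure $\mu_z^{(r)}$ is uniform on a coset of a subgroup for $\mu$-almost every $z$. That coset contains $0$ almost surely. Hence $\mu_z$ is the Haar measure of a closed subgroup $W(z)\leq\oo$.

The invariance of $\mu$ under $a(p)$ gives
\[
W(za(p))=\{x\in\oo:px\in W(z)\}\supset W(z).
\]
For each $r$, the bounded function $z\mapsto\#(W(z)\bmod\pp^r)$ is thus nondecreasing along a measure-preserving map, and so is invariant almost everywhere. Therefore $W(za(p))=W(z)$. This says that $W(z)$ is a saturated $\Z_p$-submodule of $\oo$. In other words, $W(z)=V(z)\cap\oo$ for a $\Q_p$-subspace $V(z)\subset k$, which is constant along $a(p)$-orbits.

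Let $\nu$ be a typical $a(p)$-ergodic component of $\mu$, and let $V$ be the value of $V(z)$ on it. By (E), $\nu$ is invariant under $n(V\cap\oo)$ and under no other element of $n(\oo)$. Conjugating by powers of $a(p)$, we see that its stabilizer in $n(k)$ is exactly $n(V)$. Similarly, its stabilizer in $n'(k)$ is $n'(V')$ for a subspace $V'$. By (E),
\begin{equation}\label{eq:dims}
h_\nu(a(p))=\dim V\cdot\log p=\dim V'\cdot\log p.
\end{equation}

\begin{lemma}\label{lem:field}
If $V\neq0$, then $V=uk_1$ and $V'=u^{-1}k_1$ for some $u\in k^\times$ and some field $\Q_p\subset k_1\subset k$. In particular, $\dim V$ divides $d$.
\end{lemma}
\begin{proof}
The stabilizer of $\nu$ is a closed subgroup of $G$, hence a $p$-adic Lie group. Let $e,f\in\mathfrak{sl}_2(k)$ be the standard nilpotent elements. The Lie algebra of the stabilizer meets $ke$ in $Ve$, and meets $kf$ in $V'f$. The identities
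\[
[[ue,u'f],we]=2uu'w\,e,\qquad[[ue,u'f],w'f]=-2uu'w'f
\]
show that $V$ and $V'$ are vector spaces over the field $k_1:=\Q_p[VV']$. By \eqref{eq:dims}, we may choose nonzero $u\in V$ and $u'\in V'$. Then $uV'$ and $u'V$ are nonzero $k_1$-subspaces of $k_1$, so both equal $k_1$. The lemma follows.
\end{proof}

\subsection{Completion of the proof}
Write $\mu=\sum_{j=0}^d\mu^{[j]}$, where $\mu^{[j]}$ collects the components with $\dim V=j$. The group $A$ commutes with $a(p)$ and preserves $\mu$, so \eqref{eq:dims} shows that each $\mu^{[j]}$ is $A$-invariant.

Take $r=\ord p$. On the part $\mu^{[j]}$, the measure $\mu_z^{(r)}$ has exactly $p^j$ atoms, as does its analogue for $n'$. By \eqref{eq:model1} and \eqref{eq:model2}, the mass of $\mu^{[j]}$ therefore equals both
\[
\lambda\{\#\supp F=p^j\}\quad\text{and}\quad\lambda\{\#\supp\hat F=p^j\}.
\]
By (U), we have $\#\supp F\cdot\#\supp\hat F=p^d$ almost surely. Thus $\mu^{[j]}$ and $\mu^{[d-j]}$ have the same mass. If $0<j<d$ and this mass is positive, then $j$ and $d-j$ both divide $d$ by Lemma \ref{lem:field}. Hence $j=d/2$.

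The measure $\mu^{[d]}$ is invariant under $G^+$ and $A$, so it equals $t\,m_{\X}$ for some $t\geq0$. The measure $\mu^{[0]}$ has the same mass $t$, and has entropy zero.

Now let $\nu$ be a component of $\mu^{[d/2]}$. After translating it by an element of $A$, we may assume by Lemma \ref{lem:field} that $\nu$ is $H^+$-invariant, for one of the finitely many subfields $k_0$ of index two. Apply (R) to its $H^+$-ergodic components. The quotient $\mathfrak{sl}_2(k)/\mathfrak{sl}_2(k_0)$ is an irreducible module over the $\Q_p$-Lie algebra $\mathfrak{sl}_2(k_0)$. So the Lie algebra of $L$ is either $\mathfrak{sl}_2(k)$ or $\mathfrak{sl}_2(k_0)$.

In the first case, $L$ is open and contains $a(p^2)$, so it contains $G^+$. The component then has entropy $2d\log p$ for $a(p^2)$. Every $a(p^2)$-ergodic component of $\nu$ has entropy $d\log p$, so this case has weight zero.

In the second case, $L$ normalizes $\mathfrak{sl}_2(k_0)$. It then preserves $\mathbb{P}^1(k_0)$, so $H^+\subset L\subset H$. As $H^+$ has finite index in $H$, the closed $L$-orbit lies in a compact $H$-orbit $Z$. Since $H=H^+(A\cap H)$, the average of the component over the compact group $A/(A\cap H^+)$ is $m_Z$. The measure $\mu^{[d/2]}$ is $A$-invariant, so it is a mixture of these averages. This proves \eqref{eq:classification}.

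For the final assertion of the theorem, a singular measure of the form \eqref{eq:classification} has $t=0$, so a compact orbit exists. Conversely, suppose that $Z$ is a compact $H$-orbit. Theorem \ref{thm:scar} shows that the singular measure $m_Z$ is a quantum limit. Each $A$-translate of $m_Z^0$ has entropy $\frac d2\log p$ for $a(p)$, hence so does $m_Z$. By (E), this means that $h(m_Z)=\frac12\log q$.\qed

\section{Full support}\label{sec:full}
We now take $k=\Q_p$ and $\varpi=p$, and prove Theorem \ref{thm:support}.

\begin{lemma}[Finite uncertainty principle]\label{lem:finite}
Let $0\leq s\leq r$, and let $F$ be a nonzero function on $\Z/p^r\Z$ with $\#\supp\hat F\leq p^{r-s}$. Then $\supp F$ contains a coset of $p^{r-s}\Z/p^r\Z$.
\end{lemma}
\begin{proof}
We reduce modulo $p$, as in the usual proof of Chebotarev's theorem on roots of unity. Put $\zeta:=\psi(-1)$. The vanishing of $F$ and $\hat F$ at prescribed points is a linear system defined over $\Q(\zeta)$. Without enlarging either support, we may thus assume that $F$ takes values in $\Q(\zeta)$. After scaling, it is integral at the prime $(1-\zeta)$ and has nonzero reduction $\bar F$.

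The polynomial $P(T):=\sum_{0\leq x<p^r}F(x)T^x$ vanishes at $p^r-p^{r-s}$ or more distinct $p^r$-th roots of unity. Each of these reduces to $1$. The reduction $\bar P\in\mathbb{F}_p[T]$ is therefore divisible by $(T-1)^{p^r-p^{r-s}}$, which gives
\[
(T^{p^{r-s}}-1)\,\bar P\equiv0\pmod{T^{p^r}-1}.
\]
So $\bar F$ has period $p^{r-s}$, and its support contains a coset as required.
\end{proof}

\begin{lemma}[Porosity]\label{lem:porous}
Let $S\subsetneq\X$ be closed and $A$-invariant. There is $s\geq1$ with the following property. For all $z\in\X$ and $i\in\Z$, there exists $x\in\pp^i$ such that $z\,n(x+\pp^{i+s})$ does not meet $S$. The same holds for $n'$.
\end{lemma}
\begin{proof}
The finitely many $G^+$-orbits in $\X$ are open, and $A$ permutes them transitively. So the complement of $S$ contains a set $O$ that meets each of them and is invariant under some $K(c)$.

By the Howe--Moore theorem \cite{HM}, the element $a(p^2)$ is mixing on each $G^+$-orbit. There are finitely many $K(c)$-orbits in $\X$. Hence there is an even $j>0$ such that, for every $z$, both of the sets $zK(c)a(p^{\pm j})$ meet $O$.

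Conjugation $g\mapsto a(p^{-j})\,g\,a(p^j)$ maps $a(1+\pp^c)n'(\pp^c)$ into $K(c)$. It follows that $z\,n(x)a(p^j)\in O$ for some $x\in\pp^c$. Then $z\,n(x+\pp^{j+c})a(p^j)\subset O$, and so $z\,n(x+\pp^{j+c})$ misses $S$. This is the case $i=0$, with $s=j+c$. The general case follows on replacing $z$ by $za(p^i)$. For $n'$, use $-j$ in place of $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:support}]
Suppose that a quantum limit $\mu$ has support $S\neq\X$. By Lemma \ref{lem:invariance}, the set $S$ is $A$-invariant. Take $s$ as in Lemma \ref{lem:porous}. Choose $M\geq1$ with $(1-p^{-s})^M\leq p^{-s}$, and put $r:=Ms$.

Apply Proposition \ref{prop:model} to the indicator functions of $S\,n(\pp^r)$ and $S\,n'(\pp^r)$. We obtain a triple $(z,z',F)$ with
\[
\supp F\subset\{x:z\,n(x)\in S\,n(\pp^r)\},\qquad
\supp\hat F\subset\{y:z'n'(y)\in S\,n'(\pp^r)\}.
\]
By Lemma \ref{lem:porous}, for $0\leq i\leq r-s$, each coset of $\pp^i$ in $\oo/\pp^r$ contains a coset of $\pp^{i+s}$ that misses $\supp F$. The same is true for $\hat F$.

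Using this for $\hat F$ with $i=0,s,\dotsc,r-s$, we get
\[
\#\supp\hat F\leq(1-p^{-s})^Mp^r\leq p^{r-s}.
\]
Using it for $F$ with $i=r-s$, we see that $\supp F$ contains no coset of $\pp^{r-s}$. This contradicts Lemma \ref{lem:finite}.

The uniform lower bound follows by applying weak compactness to a nonempty compact open subset of $O$.
\end{proof}

\end{document}
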